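\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\BA}{\mathbb{A}}\newcommand{\BC}{\mathbb{C}}\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}\newcommand{\CH}{\mathcal{H}}\newcommand{\CO}{\mathcal{O}}
\newcommand{\CQ}{\mathcal{Q}}\newcommand{\CS}{\mathcal{S}}\newcommand{\CT}{\mathcal{T}}
\newcommand{\fp}{\mathfrak{p}}\newcommand{\fq}{\mathfrak{q}}
\newcommand{\RN}{\mathrm{N}}\newcommand{\tr}{\operatorname{tr}}\newcommand{\ord}{\operatorname{ord}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\PGL}{\mathrm{PGL}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Mp}{\mathrm{Mp}}\newcommand{\Pic}{\mathrm{Pic}}\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\diag}{\operatorname{diag}}\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\wh}{\widehat}\newcommand{\wt}{\widetilde}
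\newcommand{\pair}[1]{\langle #1\rangle}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newcommand{\s}{\medskip\noindent}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Explicit Gross--Zagier and Waldspurger Formulae for Two Quadratic Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Main Results}

\subsection{Introduction}

The explicit formulae of Cai, Shu and Tian \cite[Theorems 1.5 and 1.8]{CST} evaluate every constant in the Gross--Zagier formula of \cite{YZZ} and in Waldspurger's period formula, whatever the ramification. Each involves a single quadratic extension $K/F$, and pairs a Heegner cycle or a toric period of $K$ with its own dual. In this paper the second cycle may come from any quadratic extension $K'/F$.

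Theorem \ref{GZ} computes the height pairing of the Heegner cycle of $K$ with the trace of an arbitrary CM point, on any Shimura curve over any totally real field. The CM field and the conductor of the point are unrestricted. The level and the two discriminants may share any primes to any powers, dyadic primes included. Theorem \ref{all} shows that this accounts for all height pairings between CM points with different CM fields, at every level and for every central character. Theorem \ref{W} is the corresponding formula for toric periods, over any number field and for all archimedean types.

The model is the formula of Gross, Kohnen and Zagier \cite[Theorem B]{GKZ} for $X_0(N)$ and two coprime fundamental discriminants. Heegner divisors of different discriminants were studied further on modular curves in \cite{Bo,BY,Du}, on non-split Cartan curves in \cite{KS}, and on Shimura curves in \cite{KR,KRY}, always over $\BQ$. Over totally real fields, Yuan, Zhang and Zhang \cite{YZZ1} proved that the generating series of these divisors is modular, but we know of no earlier height formula for two fields there. Howard and Shnidman \cite{HS} proved everywhere unramified analogues of both our formulae over function fields. Work on other test vectors \cite{HN,HSY} and on higher weights \cite{Qiu,Liu} keeps a single quadratic field.

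We compare two theta lifts by multiplicity one in half-integral weight. This idea goes back to Kohnen \cite{Ko} and \cite{GKZ}, and was combined with the modularity of Heegner divisors in \cite{BY}. The formulae of \cite{CST} are used to fix one constant and are not reproved. The main new step is local. We show that a transfer of Jacquet's type \cite{J} matches a single orbit of quadratic embeddings with a single orbit of binary forms, for all ramification. This gives both the sign and the exact constant.

\medskip

To show the shape of the result, we first specialize it to $\BQ$ and to maximal orders. Let $E/\BQ$ be an elliptic curve of conductor $N$ and root number $-1$, with normalized newform $\phi$. Let $R$ be an order of reduced discriminant $N$ in an indefinite quaternion algebra. Suppose that $R$ contains the rings of integers of imaginary quadratic fields $K,K'$, with discriminants $D,D'$ and with $2u,2u'$ units. Let $f$ be a non-constant morphism from the Shimura curve of level $\wh R^\times$ to $E$ which sends Hodge classes to torsion and is invariant under $K_p^\times$ for $p\mid(N,D)$. Apply $f$ to the fixed points of $K^\times$ and $K'^\times$ and take traces from the Hilbert class fields. This gives points $P_K$ and $P_{K'}$.

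The integer $\rho=\frac12\tr(\sqrt D\sqrt{D'})$ satisfies $\rho^2\equiv DD'\bmod 4N$. Consider the primitive integral forms $\fq=[a,b,c]=aX^2+bXY+cY^2$ with
\[
b^2-4ac=DD',\qquad N\mid a,\qquad b\equiv\rho\bmod 2N .
\]
Let $\chi_D(\fq)$ be the value of $\left(\frac D\cdot\right)$ at an integer prime to $D$ represented by $\fq$. Let $\gamma_\fq$ be the geodesic joining the roots of $\fq$, oriented by $dz/\fq(z,1)>0$ and taken modulo the stabilizer of $\fq$ in $\Gamma_0(N)$.

\begin{thm}\label{A}
Let $\nu$ be the number of primes dividing all of $N$, $D$ and $(\rho^2-DD')/4N$. Then
\[
L'(1,E)\sum_{\fq\bmod\Gamma_0(N)}\chi_D(\fq)\int_{\gamma_\fq}\phi(z)\,dz
=2^{-\nu}\cdot\frac{4\pi(\phi,\phi)_{\Gamma_0(N)}}{uu'}\cdot\frac{\pair{P_K,P_{K'}}_K}{\deg f},
\]
where $(\phi,\phi)_{\Gamma_0(N)}=\iint_{\Gamma_0(N)\backslash\CH}|\phi|^2dxdy$ and $\pair{\ ,\ }_K$ is the N\'eron--Tate pairing relative to $K$.
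\end{thm}

\s{\bf Notations for the first two sections}. Let $F$ be a number field of degree $d$, with integers $\CO$, discriminant $D_F$, different $\delta$ and ad\`eles $\BA$. Let $\psi$ be the standard character of $F\backslash\BA$, equal to $e^{2\pi ia}$ at real places. Let $K/F$ be a quadratic field extension with relative discriminant $D$ and character $\eta$. Let $S$ be the set of real places not split in $K$. Let $B\supset K$ be a quaternion algebra with reduced norm $\RN$ and trace zero part $B_0$, and put $G=B^\times/F^\times$. Fix $0\ne x_1\in K\cap B_0$ and put $m_1=\RN(x_1)$. We write
\[
a(u)=\smat u001,\qquad n(u)=\smat1u01,\qquad J=\smat01{-1}0,\qquad H=\smat100{-1}.
\]

Let $\sigma$ be a cuspidal representation of $\PGL_2(\BA)$ of conductor $N$. Its $L$-functions are complete, and a superscript lists omitted factors. We treat two cases together.
\begin{itemize}
\item[(GZ)] $F$ is totally real, $K$ is totally imaginary, $B$ is split at exactly one real place, and $\sigma$ has parallel weight $2$. Here $\pi$ is the Jacquet--Langlands transfer of $\sigma$ to $G(\BA_f)$, realized on a Shimura curve as in \S\ref{sGZ}. In local statements at infinity, $B_v$ and $\pi_v$ are read as the Hamilton quaternions and the trivial representation.
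\item[(W)] $F$ is arbitrary and $\pi$ is an automorphic representation of $G(\BA)$ with transfer $\sigma$.
\end{itemize}
As in \cite{CST} we impose the Tunnell--Saito condition, without which the cycle of $K$ vanishes:
\begin{equation}\label{TS}
\epsilon(\sigma_v)\,\epsilon(\sigma_v\otimes\eta_v)=\eta_v(-1)\,\epsilon(B_v)\qquad\text{for all }v .
\end{equation}
Here $\epsilon(\sigma_v)$ is the root number, and $\epsilon(B_v)$ is $1$ if $B_v$ is split and $-1$ otherwise.

Let $R\supset\CO_K$ be an order of reduced discriminant $N$, and put $U=\wh R^\times$. At each place split in $K$, identify $B_v$ with $M_2(F_v)$ so that $K_v$ is diagonal and, for finite $v$, $U_v=U_0(N)_v$. At $v\in S$ with $B_v$ split, identify $B_v$ with $M_2(\BR)$ so that $x_1=\sqrt{m_1}J$. Let $V(\pi)$ be the line of test vectors called $V(\pi,1)$ in \cite{CST}. Its vectors are fixed by $U$, are fixed by $K_v^\times$ for the non-split $v\mid N$ and for $v\in S$, and are new vectors at the other infinite places \cite[Propositions 3.7 and 3.8]{CST}.

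\subsection{The Period of a Pair of Embeddings}\label{speriod}

A \emph{datum} is a pair $Q=(x_0,g)$, where $x_0\in B_0$ generates a quadratic field $K'$ and $g\in B_\BA^\times$. The basic example is $P=(x_1,1)$. Put
\[
x=g^{-1}x_0g,\qquad m=\RN(x_0),\qquad T=K'^\times/F^\times,\qquad \CO'=K'\cap g\wh Rg^{-1}.
\]
In case (GZ) we require $K'$ to be totally imaginary and take $g\in\wh B^\times$. In case (W) we normalize $g_v$ for $v\in S$ so that $x_v\in\BR_{>0}x_1$ if $m>0$ at $v$, and $x_v\in\BR_{>0}H$ if $m<0$ at $v$.

For a finite place $v$, write $\CO_{K,v}=\CO_v[\tau]$ and $R_v\cap F_v[x_v]=\CO_v[y]$. Define $\alpha,\beta\in F_v^\times$ and $\rho_v,\xi_v\in\CO_v$ by
\begin{equation}\label{inv}
x_1=\alpha(\bar\tau-\tau),\qquad x_v=\beta(y-\bar y),\qquad \rho_v=\tr\big(y(\tau-\bar\tau)\big),\qquad \xi_v=(\tau y-y\tau)^2 .
\end{equation}
Then $\xi_v\in N\CO_v$, as we shall see in \S\ref{sorders}. Put
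\[
\Sigma_Q=\{v\mid(N,D):\ \ord_v\xi_v>\ord_vN,\ \text{and $\CO'_v$ is maximal if $v^2\mid N$}\}.
\]
In particular $\Sigma_P=\{v\mid(N,D)\}$.

Let $\CQ$ be the space of binary quadratic forms in $\mathbf u=(X,Y)^t$. The group $\PGL_2$ acts on it by $(\fq\circ h)(\mathbf u)=\fq(h\mathbf u)/\det h$. At every place we attach to $Q$ a form $\fq_v$ of discriminant $m_1m$ and a sign $s_v$.
\begin{itemize}
\item If $v$ splits in $K$ and $x_1=\diag(-\alpha,\alpha)$, put $\fq_v=\iota_v(x_v):=\frac\alpha2\det(x_v\mathbf u,\mathbf u)$ and $s_v=1$.
\item If $v$ is finite and non-split, put $\fq_v=\alpha\beta\,[\xi_v,\rho_v,1]$ and $s_v=\eta_v(\alpha\beta)$.
\item If $v\in S$, put $\fq_v=\sqrt{m_1m}\,[0,1,0]$ for $m>0$ and $\fq_v=\frac12\sqrt{|m_1m|}\,[1,0,1]$ for $m<0$, and $s_v=1$.
\end{itemize}
Choose $\fq_0\in\CQ(F)$ of discriminant $m_1m$ and $g'\in\GL_2(\BA)$ with $\fq_0\circ g'=(\fq_v)_v$. The stabilizer $T'\subset\PGL_2$ of $\fq_0$ is the torus of the third quadratic subfield of $KK'$, or a split torus if $K'\cong K$.

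We give volume one to $T(\BA_f)\cap gUg^{-1}$ and to $T'(\BA_f)\cap g'U_0(N)g'^{-1}$, the intersections being taken modulo the centre. At an infinite place a compact torus has volume one, and a split torus has the measure $d^\times a=L(1,1_v)\,da/|a|_v$ with $da$ self-dual.

One more convention is needed, only for Maass forms. Call a principal or complementary series of $\PGL_2(\BR)$ \emph{odd} if $a(-1)$ acts by $-1$ on its vector of weight zero, and \emph{even} otherwise. Put $\partial=\frac1{8\pi}\frac d{du}\big|_{u=0}n(u)$. When a form $f$ is integrated over a torus, $f^*$ denotes $f$ with $\partial$ applied at each $v\in S$ where the torus is split and the representation is odd.

Let $\phi^\sharp\in\sigma$ have Whittaker function $\prod_vW_v$, where the $W_v$ are as follows.
\begin{itemize}
\item For $v\notin S$, $W_v$ is the normalized new vector of \cite{CST}. Thus $W_v(a(\delta_v^{-1}))=|\delta|_v^{-1/2}$ for finite $v$, and the Hecke integral of $W_v$ is $L(s,\sigma_v)$ for infinite $v$.
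\item For $v\in S$, $W_v$ has the least non-negative weight and $\int W_v(a(u))\sgn(u)\,d^\times u=i$. If $\sigma_v$ is even, $W_v$ is replaced by $\partial W_v$ in this normalizing condition.
\end{itemize}
Put $\varphi=\phi^\sharp\cdot\eta\circ\det\in\sigma\otimes\eta$.

\begin{defn}
Call $Q$ \emph{reduced} if $\CO'_v$ is maximal for all $v\nmid N$. For such $Q$ put
\[
\CC(Q)=\prod_vs_v\cdot\int_{T'(F)\backslash T'(\BA)}\varphi^*(tg')\,dt .
\]
In general, change $g$ at the finite places $v\nmid N$ to get a reduced datum $Q^\circ$, and put $\CC(Q)=\CC(Q^\circ)\prod_{v\nmid N}e_v$. Here, if $\CO'_v$ has conductor exponent $j$, then $e_v$ is the coefficient of $X^j$ in
\[
\frac{(1-X)(1-\eta'_vX)}{1-a_vX+q_vX^2}.
\]
The number $a_v$ is the Hecke eigenvalue of $\sigma_v$, $q_v$ is the residue cardinality, and $\eta'_v=1,-1,0$ as $v$ is split, inert or ramified in $K'$.
\end{defn}

The theorems hold for all the choices made above. We shall show that
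\begin{equation}\label{CP}
\CC(P)=\sqrt{|D_F|\,\|D\|}\cdot L^{(D,S)}(1/2,\sigma\otimes\eta),
\end{equation}
where $\|D\|$ is the norm of $D$.

\subsection{The Explicit Gross--Zagier Formula}\label{sGZ}

Let $X$ be the tower of Shimura curves of $B$ over the totally real field $F$. Let $A$ be a simple abelian variety parametrized by $X$, and fix an embedding of $M=\mathrm{End}^0(A)$ in $\BC$. Let $\pi_A$ be the representation of $\wh B^\times$ on the morphisms $X\to A$ that kill Hodge classes, and let $\omega_A$ be its central character. We extend scalars from $M$ to $\BC$ in $\pi_A$, in $A(\bar F)_\BQ$ and in their counterparts for $A^\vee$. As in \cite[\S1.2]{CST}, we have the N\'eron--Tate pairing $\pair{\ ,\ }_K$ relative to $K$ and the pairing $(f_1,f_2)_U=f_1\circ f_2^\vee$ formed on the Jacobian of $X_U$.

Let $\mu$ be a Hecke character of $F$ with $\omega_A\mu^2=1$. Let $\pi=\pi_A\otimes\mu$ be the space of functions
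\[
[z,g]\longmapsto f([z,g])\,\mu(\RN g),\qquad f\in\pi_A,\ z\in\CH,\ g\in\wh B^\times,
\]
and put $\wt\pi=\pi_{A^\vee}\otimes\mu^{-1}$. Both have trivial central character and the same transfer $\sigma$. Write $L(s,A,\mu)=L^{(\infty)}(s-\frac12,\sigma)$. The form $\phi=(2\pi i)^{-d}\phi^\sharp$ is the Hilbert newform of \cite{CST}. Let $(\phi,\phi)_{U_0(N)}$ be the integral of $|\phi|^2$ over $\GL_2(F)_+\backslash\CH^d\times\GL_2(\BA_f)/U_0(N)$, for the measure $dxdy/y^2$ on each $\CH$.

A datum $Q$ gives the CM point $[z,g]$, where $z\in\CH$ is fixed by $K'^\times$. Every CM point arises in this way. For $f\in V(\pi)$ or $V(\wt\pi)$ put
\[
Q^0(f)=\sum_{t\in\wh K'^\times/K'^\times\wh F^\times\wh\CO'^\times}f([z,tg]),\qquad
u_Q=[\CO'^\times:\CO^\times]\cdot\#\ker(\Pic\,\CO\to\Pic\,\CO').
\]
Thus $P^0(f)$ is a Heegner cycle for the character $\chi=\mu\circ\RN_{K/F}$. The number $u_Q$ is the order of $T(F)\cap gUg^{-1}$ in $G(\BA_f)$. We may therefore put
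\[
I_Q(f)=\int_{T(F)\backslash T(\BA_f)}f([z,tg])\,dt=u_Q^{-1}Q^0(f),\qquad Z_Q(f)=2^{-\#\Sigma_Q}I_Q(f).
\]
Under \eqref{TS}, $\sigma$ and $\sigma\otimes\eta$ have opposite root numbers. Since $\mu$ and $\mu\eta$ give the same $\chi$, the condition $\epsilon(\sigma)=-1$ below only selects one of the two.

\begin{thm}[Explicit Gross--Zagier formula for two fields]\label{GZ}
Assume \eqref{TS} and $\epsilon(\sigma)=-1$. Let $f_1\in V(\pi)$ and $f_2\in V(\wt\pi)$ be non-zero. Then for every CM point $Q$,
\begin{equation}\label{main}
L'(1,A,\mu)\cdot\CC(Q)=2^{-\#\Sigma_Q}\cdot\frac{(8\pi^2)^d(\phi,\phi)_{U_0(N)}}{u_Pu_Q\sqrt{|D_F|}}\cdot\frac{\pair{P^0(f_1),Q^0(f_2)}_K}{(f_1,f_2)_U}.
\end{equation}
Moreover, for $f=f_1$ or $f_2$, the points themselves satisfy
\begin{equation}\label{linear}
\CC(P)\,Z_Q(f)=\CC(Q)\,Z_P(f).
\end{equation}
\end{thm}

For $Q=P$, formula \eqref{main} is \cite[Theorem 1.5]{CST} for $(\pi,1)$. If $\CC(P)\neq0$, the two assertions together give, for any two CM points,
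\begin{equation}\label{two}
\frac{\pair{Z_{Q_1}(f_1),Z_{Q_2}(f_2)}_K}{(f_1,f_2)_U}
=2^{-\#\Sigma_P}\cdot\frac{\sqrt{|D_F|}\,L'(1,A,\mu)}{(8\pi^2)^d(\phi,\phi)_{U_0(N)}}\cdot\frac{\CC(Q_1)\CC(Q_2)}{\CC(P)} .
\end{equation}

The next theorem shows that no other pairings between different fields occur. Let $\mathbf e_\mu$ be the projector $p\mapsto\int p^\gamma\mu(\gamma)\,d\gamma$, for the probability measure on $\Gal(\bar F/F)$.

\begin{thm}[Arbitrary vectors and characters]\label{all}
Let $Q_1,Q_2\in X(\bar F)$ be CM points with non-isomorphic CM fields $K,K'$. For all $f_1\in\pi_A$ and $f_2\in\pi_{A^\vee}$,
\[
\pair{f_1(Q_1),f_2(Q_2)}_K=\sum_{\omega_A\mu^2=1}\pair{\mathbf e_\mu f_1(Q_1),\mathbf e_{\mu^{-1}}f_2(Q_2)}_K .
\]
A term vanishes unless $\pi=\pi_A\otimes\mu$ and $K$ satisfy the hypotheses of Theorem \ref{GZ} and $L'(1,A,\mu)\CC(P)\ne0$. In that case it is a finite linear combination of the numbers \eqref{two}, obtained by writing $f_1\otimes\mu$ and $f_2\otimes\mu^{-1}$ as combinations of translates of test vectors.
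\end{thm}

In particular, a Heegner cycle $P_\chi^0(f_1)$ of \cite{CST} whose character does not factor through $\RN_{K/F}$ is orthogonal to all CM points of all other fields.

\subsection{The Explicit Waldspurger Formula}

We turn to case (W). For $f\in V(\pi)$ put
\[
I_Q(f)=\int_{T(F)\backslash T(\BA)}f^*(tg)\,dt,\qquad Z_Q(f)=2^{-\#\Sigma_Q}I_Q(f).
\]
Let $\phi^0\in\sigma$ be the normalized new vector of \cite[\S1.3]{CST}, with Whittaker function $\prod W_v^0$. For $v\in S$ put $\Omega_v=\int|W_v^0(a(u))|^2d^\times u$. This is a product of Gamma values, listed in \cite[\S3.4]{CST}. We use the bilinear pairings $\pair{\ ,\ }_U$ and $\pair{\ ,\ }_{U_0(N)}$ of \cite[\S1.3]{CST}. Up to a common factor, each is the Petersson pairing for the Tamagawa measure divided by the volume of the level group \cite[Lemma 2.2]{CST}.

\begin{thm}[Explicit Waldspurger formula for two fields]\label{W}
Let $F$ be any number field and assume \eqref{TS}. For non-zero $f_1,f_2\in V(\pi)$ and every datum $Q$,
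\[
L^{(S)}(1/2,\sigma)\cdot\CC(Q)=2^{-\#\Sigma_Q}\prod_{v\in S}\frac{2\pi}{\Omega_v}\cdot\frac{\pair{\phi^0,\overline{\phi^0}}_{U_0(N)}}{\sqrt{|D_F|}}\cdot\frac{I_P(f_1)\,I_Q(f_2)}{\pair{f_1,f_2}_U}.
\]
The relation \eqref{linear} also holds.
\end{thm}

By twisting, this covers the periods against $\mu\circ\RN$ of a representation with central character $\mu^{-2}$. We make no claim about periods against other characters.

\s{\bf Example}. Let $F=\BQ$, let $\phi$ be the newform of weight $2$ and level $11$, and let $B$ be definite of discriminant $11$. The test vector takes the values $3$ and $-2$ on the classes whose orders contain $\BZ[e^{2\pi i/3}]$ and $\BZ[i]$. So $Z_P(f)=1$ for $K=\BQ(\sqrt{-3})$, and $Z_Q(f)=-1$ for $\CO'=\BZ[i]$. On the other side, $\CC/2\pi$ is a sum of the kind in Theorem \ref{A}. For $P$ it runs over $[0,3,\pm1]$. For $Q$ it runs over $[\pm22,10,\pm1]$, whose automorphs send $0$ to $\mp1/3$. Hence $\CC(P)=2\pi\int_{-1/3}^{1/3}\phi\,dz=-\CC(Q)$, in agreement with \eqref{linear}.

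\section{Reduction to Local Theory}

\subsection{Theta Lifts}

Give $B_0$ the quadratic form $\RN$, and give $\CQ$ the form $(b^2-4ac)/m_1$. Let $r$ denote the Weil representations of the metaplectic group $\Mp_2$ on their Schwartz spaces, formed with $\psi$. The space $\CQ$ is the trace zero part of $M_2$ with its norm scaled by $-1/m_1$, and this scalar has quadratic character $\eta$. We use the following results of Waldspurger \cite{W1,W2}; see also the summary in \cite[\S3]{BM}.
\begin{itemize}
\item[(T1)] The largest semisimple quotient $\theta(\pi_v)$ of the $G(F_v)$-coinvariants of $\CS(B_{0,v})\otimes\pi_v$ is irreducible. The same holds for the quotient $\theta'(\sigma_v\otimes\eta_v)$ formed with $\CQ$. No irreducible representation is a quotient of $\CS(B_{0,v})$ for both quaternion algebras over $F_v$.
\item[(T2)] Under \eqref{TS}, $\theta(\pi_v)\cong\theta'(\sigma_v\otimes\eta_v)$.
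\item[(T3)] The genuine cusp forms on $\Mp_2(\BA)$ have multiplicity one. The global theta lifts of $\sigma\otimes\eta$ and, in case (W), of $\pi$ are cuspidal. The former vanishes if $L(1/2,\sigma\otimes\eta)=0$.
\end{itemize}
We identify the two representations in (T2) and write $\vartheta_v,\vartheta'_v$ for the quotient maps.

Let $\Theta'(\Phi'\otimes\varphi)$ be the theta lift of $\varphi$ with respect to $\Phi'\in\CS(\CQ(\BA))$. In case (W), let $\Theta(\Phi\otimes f)$ be that of $f$ with respect to $\Phi\in\CS(B_0(\BA))$. Give the images of $U$ and $U_0(N)$ volume one. By unfolding, the $m$-th Fourier coefficients at $\tilde g\in\Mp_2(\BA)$ are
\begin{equation}\label{coef}
\int_{T(F)\backslash G(\BA)}r(\tilde g)\Phi(h^{-1}x_0h)f(h)\,dh,\qquad
\int_{T'(F)\backslash\PGL_2(\BA)}r(\tilde g)\Phi'(\fq_0\circ h)\varphi(h)\,dh .
\end{equation}

To define $\Theta$ in case (GZ) we need a lemma, which does not assume \eqref{TS}.

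\begin{lem}\label{conj}
In case (GZ), for every $f\in\pi$,
\[
\int_{T(F)\backslash T(\BA_f)}f([\bar z,tg])\,dt=-\epsilon(\sigma)\int_{T(F)\backslash T(\BA_f)}f([z,tg])\,dt .
\]
\end{lem}

\begin{proof}
Take $j\in B^\times$ with $jx_0=-x_0j$. It exchanges $z$ and $\bar z$. So the left side is $\ell(\pi(j^{-1}g)f)$, where $\ell(f)=\int f([z,t])dt$. By \cite[Theorem 4]{Pr}, $j$ acts on the $T(F_v)$-invariant linear forms on $\pi_v$ by $\epsilon(\sigma_v)\epsilon(B_v)$. The product of these signs over the finite places is $(-1)^d\epsilon(\sigma)\cdot(-1)^{d-1}$.
\end{proof}

Let $U'$ be a neat open compact subgroup fixing $\Phi\in\CS(\wh B_0)$ and $f\in\pi$. For totally positive $m=\RN(x_0)$, Kudla's special divisor on $X_{U'}$ is
\[
\mathcal Z(m,\Phi)=\sum_{(w,h)\in K'^\times\backslash\{z,\bar z\}\times\wh B^\times/U'}\Phi(h^{-1}x_0h)\,[w,h].
\]
It is zero if $m\notin\RN(B_0)$, and $\mathcal Z(0,\Phi)$ is a multiple of the Hodge bundle. Let $\mathcal W_m$ be the holomorphic Whittaker function of weight $3/2$, with value $\prod_v\varrho_v^{3/2}e^{-2\pi m_v\varrho_v^2}$ at $\diag(\varrho,\varrho^{-1})$. The modularity theorem of \cite{YZZ1}, due to Borcherds \cite{Bo} for $F=\BQ$, says that
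\[
\sum_m\mathcal Z(m,r(\tilde g_f)\Phi)\,\mathcal W_m(\tilde g_\infty)
\]
is an automorphic form on $\Mp_2(\BA)$ with values in $\Pic(X_{U',\BC})_\BC$ modulo cusps.

The function $f$ induces a linear map on this Picard group. It kills Hodge classes, and it kills cusps by the Manin--Drinfeld theorem. Fix a linear form $l$ on $A(\BC)_\BQ\otimes_M\BC$ and apply $l\circ f$ to the series. The result is a holomorphic cusp form of weight $3/2$. Suppose that $\epsilon(\sigma)=-1$. By Lemma \ref{conj}, after division by a constant depending only on $U'$, its $m$-th coefficient is
\begin{equation}\label{coefGZ}
\mathcal W_m(\tilde g_\infty)\int_{T(F)\backslash G(\BA_f)}r(\tilde g_f)\Phi(h^{-1}x_0h)\,l\big(f([z,h])\big)\,dh .
\end{equation}
We call this form $\Theta(\Phi\otimes f)$. By \eqref{coefGZ}, the map $\Theta$ is independent of $U'$, is $G(\BA_f)$-invariant, and is $\Mp_2(\BA_f)$-equivariant.

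\subsection{Two Period Computations}

\begin{lem}
Formula \eqref{CP} holds.
\end{lem}

\begin{proof}
For $Q=P$ take $\fq_0=[0,m_1,0]$, so that $T'$ is the diagonal torus. At split places and at $v\in S$ we have $\fq_v=\fq_0$, and we take $g'_v=1$. Let $v$ be finite and non-split, and put $D_v=(\tau-\bar\tau)^2$. Then $\xi_v=0$ and $\fq_v=[0,m_1,\alpha\beta]$, so we take $g'_v=n(w)$ with $w=\alpha\beta/m_1$. Here $wD_v$ is a unit, and $s_v=\eta_v(w)$ because $m_1$ is a norm.

The integral unfolds to a product of local Hecke integrals. The factor at $v\in S$ is $i=\epsilon(1/2,\eta_v,\psi_v)$. At the other infinite places it is $L(1/2,\sigma_v)$. At a finite $v\nmid D$ it is
\[
|\delta|_v^{-1/2}\eta_v(\delta_v)L(1/2,\sigma_v\otimes\eta_v)=|\delta|_v^{-1/2}\epsilon(1/2,\eta_v,\psi_v)L(1/2,\sigma_v\otimes\eta_v).
\]
At $v\mid D$ the group $1+D\CO_v$ has volume one, and the factor is $\int W_v(a(u))\psi_v(uw)\eta_v(uw)\,d^\times u$. Only $u\in\delta_v^{-1}\CO_v^\times$ contributes, and the resulting Gauss sum equals $|\delta D|_v^{-1/2}\epsilon(1/2,\eta_v,\psi_v)$. The local root numbers of $\eta$ have product $1$.
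\end{proof}

\begin{lem}\label{hecke}
For $f\in V(\pi)$ we have $Z_Q(f)=Z_{Q^\circ}(f)\prod_{v\nmid N}e_v$.
\end{lem}

\begin{proof}
Fix $v\nmid N$ and vary $g_v$. For a fixed measure, the toric integral is a $T(F_v)$-invariant function on the tree of $\PGL_2(F_v)$ with Hecke eigenvalue $a_v$. It depends only on the conductor exponent $j$ of the vertex. A vertex with $j=0$ has $1+\eta'_v$ neighbours of exponent $0$, and its other neighbours have exponent $1$. A vertex with $j\ge1$ has one neighbour of exponent $j-1$ and $q_v$ of exponent $j+1$. Our normalization multiplies the measure by $q_v^{j-1}(q_v-\eta'_v)$ when $j\ge1$. So the normalized integrals $I_j$ satisfy
\[
a_vI_0=I_1+(1+\eta'_v)I_0,\qquad a_vI_1=I_2+(q_v-\eta'_v)I_0,\qquad a_vI_j=I_{j+1}+q_vI_{j-1}\quad(j\ge2).
\]
These relations give the generating function that defines $e_v$.
\end{proof}

\subsection{Comparison of the Theta Lifts}

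Call $\Phi'=\otimes\Phi'_v\in\CS(\CQ(\BA))$ \emph{admissible} if $\Phi'_v$ is the function of Lemma \ref{arch} for $v\in S$, and
\begin{equation}\label{equiv}
\Phi'_v(\fq\circ k)=\eta_v(\det k)\,\Phi'_v(\fq)\qquad\text{for finite $v$ and }k\in U_0(N)_v .
\end{equation}
Define $\CT\Phi'=\otimes\CT_v\Phi'_v$ as follows. At a split place, $\iota_v$ is an equivariant isometry $B_{0,v}\to\CQ_v$, and $\CT_v\Phi'_v=\Phi'_v\circ\iota_v$. At a finite non-split place, $\CT_v$ is the transfer \eqref{transfer}. At $v\in S$, $\CT_v\Phi'_v$ is the function $\Phi_v$ of Lemma \ref{arch}. In case (GZ) the infinite components of $\CT\Phi'$ are omitted.

\begin{prop}\label{compare}
Let $f\in V(\pi)$. Either $\Theta'(\Phi'\otimes\varphi)=0$ for all admissible $\Phi'$, or there is a constant $c$ such that
\[
\Theta(\CT\Phi'\otimes f)=c\,\Theta'(\Phi'\otimes\varphi)\qquad\text{for all admissible }\Phi' .
\]
\end{prop}

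\begin{proof}
We may assume that the first alternative fails and that the map $\Theta$ is non-zero. The space of cusp forms is semisimple. By (T1), the images of $\Theta$ and $\Theta'$ therefore generate irreducible representations, and the two maps are multiples of $\otimes\vartheta_v$ and $\otimes\vartheta'_v$. In case (GZ) the infinite components for $\Theta$ are the holomorphic discrete series of weight $3/2$, which is the lift of the trivial representation of the compact group $\mathrm{SO}_3$. By (T2) and (T3), the two representations are the same space of automorphic forms.

It remains to find constants $c_v$, independent of $\Phi'_v$, with
\[
\vartheta_v(\CT_v\Phi'_v\otimes f_v)=c_v\,\vartheta'_v(\Phi'_v\otimes\varphi_v).
\]
At a split place, $\iota_v$ identifies the two local lifts, and $f_v$ and $\varphi_v$ are both new vectors. At a finite non-split place the assertion is Proposition \ref{local}. At $v\in S$ the vector on the right is non-zero, both vectors have the same weight, and weights have multiplicity at most one. For almost all $v$, the map $\CT_v$ matches the standard lattice functions (see \S\ref{stransfer}), so that $c_v=1$.
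\end{proof}

\subsection{Proof of Main Results}

We now prove the theorems of Section 1, using the local results of Section 3.

\s{\bf Proof of \eqref{linear} in both cases}. By Lemma \ref{hecke} we may take $Q$ reduced. For finite $v$, choose $\Phi'_v$ satisfying \eqref{equiv} whose restriction to the forms of discriminant $m_1m$ is
\begin{equation}\label{choice}
\fq_v\circ k\longmapsto s_v\eta_v(\det k)\quad(k\in U_0(N)_v),\qquad\text{and $0$ off this orbit}.
\end{equation}
This function is well defined by Lemma \ref{forms}. To obtain $\Phi'_v$, extend it in any way and average. For almost all $v$ we can, and do, take the characteristic function of the integral forms.

Evaluate the $m$-th Fourier coefficients at the element with components $\diag(\varrho_v,\varrho_v^{-1})$ for $v\in S$, where $\varrho_v>0$, and $1$ elsewhere. Toric periods factor into local functionals by multiplicity one, so \eqref{coef} and \eqref{coefGZ} may be treated place by place.
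\begin{itemize}
\item At the finite places, \eqref{choice} reduces the second integral in \eqref{coef} to $\prod s_v$ times the integral over $T'(\BA_f)g'$, with the measure of \S\ref{speriod}. By Proposition \ref{match}, the first integral reduces in the same way to $2^{-\#\Sigma_Q}\prod_{v\mid D}\gamma_v$ times the integral over $T(\BA_f)g$. So does \eqref{coefGZ}.
\item At $v\in S$, put $\lambda_v=\varrho_v|m|_v^{1/2}$. Divide both coefficients by $\frac12\varrho_v^{3/2}\lambda_v^{\kappa}e^{-2\pi\lambda_v^2}$ and let $\varrho_v\to\infty$, as in Lemma \ref{arch}. In case (GZ) we have $\kappa=0$, and $\mathcal W_m$ leaves only a constant.
\item At the other infinite places the two local integrals are identified by $\iota_v$. Let the restriction of $\Phi'_v$ to the quadric tend to the Dirac mass at $\fq_v$.
\end{itemize}
These operations turn $\Theta'(\Phi'\otimes\varphi)$ into $\CC(Q)$. They turn $\Theta(\CT\Phi'\otimes f)$ into $\gamma\,l(Z_Q(f))$, where $\gamma\ne0$ is independent of $Q$, and $l$ is omitted in case (W).

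By Proposition \ref{compare}, either $\CC(Q)=0$ for all $Q$, or $\gamma\,l(Z_Q(f))=c\,\CC(Q)$ for all $Q$. In both situations $\CC(P)\,l(Z_Q(f))=\CC(Q)\,l(Z_P(f))$. Since $l$ is arbitrary, \eqref{linear} follows. With (T3), the computation also shows that
\begin{equation}\label{vanish}
L(1/2,\sigma\otimes\eta)=0\quad\Longrightarrow\quad\CC(Q)=0\text{ for all }Q .
\end{equation}

\s{\bf Proof of Theorem \ref{GZ}}. Let $\Sigma=\{v\mid D:v^2\mid N\}$ and $\mathcal L(s)=L^{(\Sigma,S)}(s,\sigma)L^{(\Sigma,S)}(s,\sigma\otimes\eta)$. For the trivial character of $K$, \cite[Theorem 1.5]{CST} states that
\begin{equation}\label{diagonal}
\mathcal L'(1/2)=2^{-\#\Sigma_P}\cdot\frac{(8\pi^2)^d(\phi,\phi)_{U_0(N)}}{\sqrt{|D_K|}}\cdot\frac{\pair{I_P(f_1),I_P(f_2)}_K}{(f_1,f_2)_U},
\end{equation}
where $|D_K|=|D_F|^2\|D\|$. For $\mu\ne1$ we apply it to the twist of $A$ by $\mu$. Equivalently, the formula of \cite{YZZ} for $(A,\mu\circ\RN_{K/F})$ is term by term that for $(\pi,1)$, and \cite{CST} derives \eqref{diagonal} from the latter.

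For $v\in\Sigma$ we have $L(s,\sigma_v)=1$, since $\sigma_v$ has trivial central character and conductor exponent at least $2$. For the other $v\mid D$, $\sigma_v$ has conductor exponent at most $1$, so $L(s,\sigma_v\otimes\eta_v)=1$. Hence
\begin{equation}\label{factor}
\mathcal L(s)=L^{(S)}(s,\sigma)\,L^{(D,S)}(s,\sigma\otimes\eta).
\end{equation}
The first factor vanishes at $1/2$. So \eqref{CP} and \eqref{diagonal} give \eqref{main} for $Q=P$. If $\CC(P)\ne0$, the general case follows by applying \eqref{linear} to $f_2$.

Suppose that $\CC(P)=0$. Local $L$-factors are finite at $1/2$, so $L(1/2,\sigma\otimes\eta)=0$. The left side of \eqref{main} then vanishes by \eqref{vanish}. A polarization and complex conjugation carry $V(\pi)$ to $V(\wt\pi)$, and make the height pairing a positive definite Hermitian form. Thus \eqref{diagonal} gives $I_P(f_1)=0$, and the right side vanishes too.

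\s{\bf Proof of Theorem \ref{W}}. By \cite[Lemma 2.3]{CST}, our $I_P(f)$ equals $2^{1-\#S}\nu_1^{-1}P^0_1(f)$ in the notation of that paper. The constant $C_\infty$ there is $\prod_{v\in S}\pi/(2\Omega_v)$. So \cite[Theorem 1.8]{CST} for the trivial character states that
\[
\mathcal L(1/2)=2^{-\#\Sigma_P}\prod_{v\in S}\frac{2\pi}{\Omega_v}\cdot\frac{\pair{\phi^0,\overline{\phi^0}}_{U_0(N)}}{\sqrt{|D_K|}}\cdot\frac{I_P(f_1)I_P(f_2)}{\pair{f_1,f_2}_U}.
\]
With \eqref{CP} and \eqref{factor}, this is the case $Q=P$. If $\CC(P)\ne0$, apply \eqref{linear}. If $\CC(P)=0$, then $I_P$ vanishes on the line $V(\pi)$, and $\CC(Q)=0$ by \eqref{vanish}.

\s{\bf Proof of Theorem \ref{all}}. Put $\Gamma=\Gal(\bar F/F)$. By the reciprocity law for CM points, each irreducible constituent $\mathsf r$ of the $\Gamma$-module generated by $f_1(Q_1)$ occurs in some $\mathrm{Ind}_K^F\chi$ with $\chi|_{\BA^\times}=\omega_A$. If $\mathsf r$ has dimension two, then $\det\mathsf r=\omega_A\eta$. Likewise a two-dimensional constituent for $f_2(Q_2)$ has determinant $\omega_A^{-1}\eta'$, where $\eta'$ is the character of $K'$. As $\eta\ne\eta'$, these are never dual to each other. The height pairing is $\Gamma$-invariant, so only characters $\mathsf r=\mu^{-1}$ contribute. They satisfy $\mu^{-2}=\omega_A$. This proves the decomposition.

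Let $\pi=\pi_A\otimes\mu$. The $\Gamma$-orbit of a CM point $[z,g]$ consists of the points $[z,tg]$ and $[\bar z,tg]$, and $\Gamma$ acts on the components of $X$ by reciprocity \cite[\S3.1]{YZZ}. By Lemma \ref{conj},
\begin{equation}\label{mean}
\mathbf e_\mu f([z,g])=\frac{1-\epsilon(\sigma)}2\,\mu(\RN g)^{-1}\cdot\big(\text{mean over $t$ of }(f\otimes\mu)([z,tg])\big).
\end{equation}
Embed $K$ in $B$ by means of $Q_1$, and suppose that $\mathbf e_\mu f_1(Q_1)\neq0$. Then $\epsilon(\sigma)=-1$ and $I_P\ne0$ on $\pi$. So \eqref{TS} holds by the Tunnell--Saito theorem. By \cite[Proposition 3.7]{CST}, $I_P$ is non-zero on $V(\pi)$. Positivity of the height and \eqref{main} now give $L'(1,A,\mu)\CC(P)\ne0$.

Finally, $\pi$ and $\wt\pi$ are spanned by the translates of their test vectors. If $f\otimes\mu=\pi(h)f^0$ with $f^0\in V(\pi)$, the mean in \eqref{mean} is $Q^0(f^0)$ divided by its number of terms, where $Q=[z,gh]$. This proves the last assertion.

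\s{\bf Proof of Theorem \ref{A}}. The existence of $f$ implies \eqref{TS}, and $f\in V(\pi_E)$. Take $x_1=-\sqrt D$ and $Q=(\sqrt{D'},1)$, with $\alpha=\beta=1$ at the non-split primes. Then $\#\Sigma_Q=\nu$. Each $\fq_p$ is primitive, with first coefficient in $N\BZ_p$ and middle coefficient $\rho$. By Lemma \ref{forms}, the product of the functions \eqref{choice} equals $\chi_D$ on the forms of the theorem and vanishes on the other rational forms of discriminant $DD'$. We have $\PGL_2(\BA_f)=\PGL_2(\BQ)U_0(N)$, and $\varphi\,d^\times u=2\pi\phi(z)dz$ along $\gamma_\fq$. Hence $\CC(Q)=2\pi\sum\chi_D(\fq)\int_{\gamma_\fq}\phi\,dz$, and Theorem \ref{GZ} applies.

\section{Local Theory}

\s{\bf Notations}. We drop the index $v$. Until \S\ref{sarch}, $F$ is a non-archimedean local field of characteristic zero, with maximal ideal $\fp=\varpi\CO$ and residue cardinality $q$. We give $\CO^\times$ volume one. The algebra $K$ is a field with uniformizer $\varpi_K$. The representation $\sigma$ is unitary and generic of conductor $\fp^n$, condition \eqref{TS} holds, and $f\in V(\pi)$. The vector $\varphi$ spans the line of $\sigma\otimes\eta$ on which $U_0(\fp^n)$ acts by $\eta\circ\det$.

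\subsection{Local Transfer}\label{stransfer}

Write $B_0=Fx_1\oplus W$ as an orthogonal sum. For $x\in B_0$ with component $w\in W$, put
\[
b(x)=\tfrac12\tr(x\bar x_1),\qquad \Xi(x)=\tfrac14\big(b(x)^2-m_1\RN(x)\big)=\tfrac14m_1w^2 .
\]
If $w\ne0$, then $B$ is the cyclic algebra $(K,w^2)$, so
\begin{equation}\label{sign}
\eta(\Xi(x))=\epsilon(B).
\end{equation}
For $\Phi'\in\CS(\CQ)$ and $x\notin Fx_1$ define
\begin{equation}\label{transfer}
\CT\Phi'(x)=\int_{F^\times}\Phi'\big([\Xi(x)/c,\ b(x),\ c]\big)\,\eta(c)\,d^\times c .
\end{equation}
Suppose that $K$ is unramified, $n=0$ and $2m_1$ is a unit. Then $\ord\Xi(x)$ is even, and $\CT$ takes the characteristic function of the integral forms to that of $B_0\cap R$.

Let $B^\pm$ be the two quaternion algebras over $F$, with associated $W^\pm$ and $\CT^\pm$.

\begin{lem}\label{weil}
The maps $\CT^\pm$ are $\Mp_2(F)$-equivariant maps $\CS(\CQ)\to\CS(B_0^\pm)^{K^\times}$. They identify the $\eta$-coinvariants of the diagonal torus in $\CS(\CQ)$ with
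\[
\bigoplus_\pm\CS(B_0^\pm)^{K^\times}=\bigoplus_\pm\CS(Fx_1)\otimes\CS(W^\pm)^{K^\times}.
\]
Each $\CS(W^\pm)^{K^\times}$ is an irreducible representation of $\SL_2(F)$.
\end{lem}

\begin{proof}
The coordinate $b$ splits off a common line from $B_0^\pm$ and $\CQ$. The complements are $W^\pm$ and the plane of pairs $(a,c)$. After rescaling $\psi$, their quadratic forms are $\Xi$ and $ac$. It suffices to treat these planes. Let $I(\eta)$ be the unitary principal series of $\SL_2(F)$ induced from $\eta$. It has length two. Put $w_0=\smat0{-1}10$.

For $\Psi\in\CS(F^2)$ put $\wh\Psi(c,u)=\int\Psi(a,c)\psi(au)da$. The Weil representation acts on $\wh\Psi$ by right translation. The formula
\[
F_\Psi(h)=\int_{F^\times}\wh\Psi\big((0,c)h\big)\eta(c)|c|\,d^\times c
\]
identifies the $\eta$-coinvariants of $\CS(F^2)$ with $I(\eta)$. Indeed, this is clear for the subspace where $\wh\Psi(0)=0$. On the one-dimensional quotient the torus acts by a non-unitary character, so that quotient has no $\eta$-twisted homology. Substituting $\Xi=ac$ gives
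\[
F_\Psi(w_0n(u))=\int_FO_\Psi(\Xi)\,\psi(u\Xi)\,d\Xi,\qquad O_\Psi(\Xi)=\int_{F^\times}\Psi(\Xi/c,c)\,\eta(c)\,d^\times c .
\]

By Hilbert's Theorem 90, an element $\Psi^\pm\in\CS(W^\pm)^{K^\times}$ is a function of $\Xi$. The function $h\mapsto r(h)\Psi^\pm(0)$ lies in $I(\eta)$. By \eqref{sign}, its value at $w_0n(u)$ is a fixed non-zero constant times
\[
\int_{\eta(\Xi)=\pm1}\Psi^\pm(\Xi)\,\psi(u\Xi)\,d\Xi .
\]
Dividing by these two constants, we get an equivariant injection $\bigoplus_\pm\CS(W^\pm)^{K^\times}\to I(\eta)$. As $I(\eta)$ has length two, it is bijective and both summands are irreducible. By Fourier inversion, the preimage of $F_\Psi$ is the pair of restrictions of $O_\Psi$ to the sets $\eta(\Xi)=\pm1$.
\end{proof}

\begin{prop}\label{local}
There is a constant $c$ with $\vartheta(\CT\Phi'\otimes f)=c\,\vartheta'(\Phi'\otimes\varphi)$ for all $\Phi'$ satisfying \eqref{equiv}.
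\end{prop}

\begin{proof}
The Hecke integral of $\sigma$ at $s=1/2$ converges and is non-zero on the new vector. View it as a vector $\zeta$ in the full dual of the contragredient of $\sigma\otimes\eta$. The diagonal torus acts on $\zeta$ by $\eta$. We scale $\zeta$ so that its projection to the $\eta\circ\det$-eigenline of $U_0(\fp^n)$ is $\varphi$. Put $\mathcal J'(\Phi')=\vartheta'(\Phi'\otimes\zeta)$, where $\zeta$ is first averaged over any open compact subgroup fixing $\Phi'$.

If $\Phi'$ satisfies \eqref{equiv}, then $\mathcal J'(\Phi')=\vartheta'(\Phi'\otimes\varphi)$. Since $\varphi$ generates $\sigma\otimes\eta$, this shows that $\mathcal J'\ne0$. The map $\mathcal J'$ factors through the coinvariants of Lemma \ref{weil}. By (T1) and (T2), it vanishes on the summand belonging to the other quaternion algebra. Thus $\mathcal J'$ and $\Phi'\mapsto\vartheta(\CT\Phi'\otimes f)$ both lie in
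\[
\Hom_{\Mp_2(F)}\big(\CS(Fx_1)\otimes\CS(W)^{K^\times},\ \theta(\pi)\big).
\]
Here $\CS(Fx_1)$ is the Weil representation of a line, and the other two representations are irreducible. Such a space has dimension at most one, by the uniqueness of Fourier--Jacobi models \cite{Sun}.
\end{proof}

\subsection{Local Orders of Quaternions}\label{sorders}

Let $\tau,y,\rho,\xi$ be as in \eqref{inv}, so that $y\in R$ and $y\notin\CO+\varpi R$. Put $D=(\tau-\bar\tau)^2$ and $\Delta=(y-\bar y)^2$. Let $Y$ be the $B^\times$-conjugacy class of $y$, and $Y_0$ its $R^\times$-conjugacy class. For $y'\in Y$ define $\rho(y')$ and $\xi(y')$ as in \eqref{inv}, and put $u(y')=\tr(\tau y')-\tr(\tau y)$. The decomposition $B=K\oplus W$ gives
\begin{equation}\label{rel}
\rho^2-4\xi=D\Delta,\qquad \rho(y')=\rho+2u(y'),\qquad \xi(y')=\xi+\rho u(y')+u(y')^2 .
\end{equation}
Two elements of $Y$ with the same $u$ have equal $K$-components, and $W$-components of equal norm. They are therefore conjugate under $K^\times$. Put
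\[
Y_1=\{y'\in Y:u(y')\in\fp^n\}.
\]

The form $\Lambda(a,b,c)=\tr((ab-ba)c)$ is alternating and trilinear on $B/F$. If $1,a,b,c$ is a basis of $R$, then $\Lambda(a,b,c)$ generates the reduced discriminant $\fp^n$. We have
\begin{equation}\label{Lambda}
\xi(y')=\Lambda(\tau,y',\tau y'),\qquad u(gyg^{-1})=\Lambda(g,y,\tau g)/\RN(g).
\end{equation}
For the second identity, note that $u(gyg^{-1})\RN(g)=\Lambda(g,y,\bar g\tau)$ and that $\bar g\tau\equiv\tau g$ modulo $F+Fg$.

The left $\CO_K$-module $R/\CO_K$ is free of rank one. Call $e\in R$ a \emph{generator} if it generates this module, that is, if $e\notin\CO_K+\varpi_KR$. By \eqref{Lambda}, every $y'\in Y\cap R$ has $\ord\xi(y')\ge n$, with equality exactly when $y'$ is a generator.

For $n\ge1$, the group $K^\times$ normalizes $R$ \cite[Lemma 3.4]{CST}. So $\varpi_KR$ lies in the radical of $R$, whose elements have trace and norm in $\fp$. If $B$ is split, $\CO_K$ lies in one maximal order when $K$ is unramified, and in two, exchanged by $\varpi_K$, when $K$ is ramified. If $R$ is not a local ring, it contains a non-trivial idempotent, so it is an Eichler order and lies in $n+1$ maximal orders. Hence for $n\ge1$ the ring $R$ is local unless $B$ is split, $K$ is ramified and $n=1$. We call $y$ \emph{exceptional} if these three conditions hold and $\CO[y]$ is not maximal.

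\begin{lem}\label{orbit}
If $n\ge1$ and $y$ is not exceptional, then $Y_1$ is the $K^\times R^\times$-conjugacy class of $y$.
\end{lem}

\begin{proof}
This class lies in $Y_1$ by \eqref{Lambda}. Conversely, let $gyg^{-1}\in Y_1$. Multiplying $g$ on the left by $K^\times$, we may assume that $g\in R\setminus\varpi_KR$. If $g\in R^\times$, we are done.

Otherwise $\RN(g)\in\fp$. Also $g$ is a generator, because $\CO_K^\times+\varpi_KR\subset R^\times$. Write $y=y_0+y_1\tau+kg$ with $y_0,y_1\in\CO$ and $k\in\CO_K$. By \eqref{Lambda},
\[
y_1\Lambda(g,\tau,\tau g)=u(gyg^{-1})\,\RN(g)\in\fp^{n+1},
\]
so $y_1\in\fp$. As $y\notin\CO+\varpi R$, we get $k\notin\varpi\CO_K$. Therefore $y=y_0+ke$, where $e=g+k^{-1}y_1\tau\in g+\varpi_K\CO_K$ is a generator and a non-unit.

We complete $k$ to an $\CO$-basis $k,k'$ of $\CO_K$ such that $k'e$ lies in the radical of $R$. If $R$ is local, any completion will do. If $R$ is not local, then $k$ is a unit, since otherwise $ke/\varpi$ would be integral and $y$ exceptional. In that case we take $k'=\varpi_Kk$.

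For $s\in\CO$ put $g_s=1+sk'e\in R^\times$. The form $\Lambda$ vanishes on the plane $Ke$, so
\[
u(g_syg_s^{-1})=\frac{s\,\Lambda(k'e,ke,\tau)}{1+s\tr(k'e)+s^2\RN(k'e)} .
\]
Here $\Lambda(k'e,ke,\tau)$ generates $\fp^n$, and $\tr(k'e),\RN(k'e)\in\fp$. By Hensel's lemma, the right side takes every value in $\fp^n$. Hence every element of $Y_1$ is $K^\times$-conjugate to some $g_syg_s^{-1}$.
\end{proof}

\subsection{Local Computations}

\begin{lem}\label{forms}
Let $\fq=[\xi,\rho,1]$.
\begin{enumerate}
\item The $U_0(\fp^n)$-orbit of $\fq$ is the set of primitive integral forms $[a,b,c]$ of the same discriminant with $a\in\fp^n$ and $b\equiv\rho\bmod2\fp^n$. This holds for any $\xi\in\fp^n$ and $\rho\in\CO$.
\item Every unit represented by $\fq$ over $\CO$ is a norm from $K$. Hence $\fq\circ k\mapsto\eta(\det k)$ is well defined on the orbit, and its value on a form is $\eta(\varepsilon)$ for any unit $\varepsilon$ that the form represents.
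\end{enumerate}
\end{lem}

\begin{proof}
(1) The set is stable under $U_0(\fp^n)$. Any member can be moved so that $c$ is a unit. For $n=0$, this holds because a primitive form represents a unit. For $n\ge1$ and $c\in\fp$, the coefficient $b$ is a unit, and we apply $n(1)$. A diagonal matrix now makes $c=1$, and a lower unipotent matrix makes $b=\rho$.

(2) Let $\varepsilon=\fq(s_1,s_2)$ be a unit. Consider the integral ternary form
\[
\mathcal N=\RN(X_0+X_1\tau+X_2s_1y)-s_2X_1X_2 .
\]
Complete squares and use $4\varepsilon=(\rho s_1+2s_2)^2-D\Delta s_1^2$. After a unipotent change of variables over $F$, we find
\[
\mathcal N=Z_0^2-\tfrac14DZ_1^2+\tfrac{\varepsilon}{D}X_2^2 .
\]
So the half-discriminant of $\mathcal N$ is the unit $-\varepsilon$, and the conic $\mathcal N=0$ is smooth over $\CO$. It has a point over the residue field, hence over $F$. At this point $X_2\neq0$, because $K$ is a field. Thus $-\varepsilon/D$ is a norm. So is $-D=\RN(\tau-\bar\tau)$, and hence so is $\varepsilon$.

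Finally, if $\fq\circ k$ represents a unit $\varepsilon$, then $\fq$ represents $\varepsilon\det k$.
\end{proof}

Identify $Y$ with the quadric $\RN=m$ in $B_0$ by $y'\mapsto\beta(y'-\bar y')$. For $\Psi_1,\Psi_2\in\CS(Y)$, write $\Psi_1\equiv\Psi_2$ if $\Psi_1\otimes f$ and $\Psi_2\otimes f$ have the same image in the $B^\times$-coinvariants of $\CS(Y)\otimes\pi$. Such functions give the same value in \eqref{coef} and \eqref{coefGZ}. Let $\delta_Q$ be $1$ if the place lies in $\Sigma_Q$, and $0$ otherwise.

\begin{prop}\label{match}
If $n=0$, assume that $\CO[y]$ is maximal. Let $\Phi'$ be as in \eqref{choice}. Then
\[
\CT\Phi'|_Y\equiv\gamma\cdot2^{-\delta_Q}\,1_{Y_0},\qquad
\gamma=\begin{cases}1,&K\text{ unramified},\\ 2,&K\text{ ramified and }n\ge1,\\ 1+a_v/(q+1),&K\text{ ramified and }n=0.\end{cases}
\]
The constant $\gamma$ is non-zero and independent of $y$.
\end{prop}

\begin{proof}
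We have $\gamma\neq0$ because $|a_v|<q+1$ for a unitary generic representation.

Let $y'\in Y\setminus K$, and put $\rho'=\rho(y')$ and $\xi'=\xi(y')$. The corresponding point of $B_0$ has $b=\alpha\beta\rho'$ and $\Xi=(\alpha\beta)^2\xi'$. Substitute $\alpha\beta c$ for $c$ in \eqref{transfer}. This cancels the sign $s_v$ and gives
\[
\CT\Phi'(y')=\int_{F^\times}\Phi_0([\xi'/c,\rho',c])\,\eta(c)\,d^\times c,
\]
where $\Phi_0$ is the function of Lemma \ref{forms}(2), extended by zero. The integral vanishes unless $y'\in Y_1$. For $y'\in Y_1$ it runs over those $c$ with $0\le\ord c\le\ord\xi'-n$ for which the form is primitive. There are three situations.
\begin{itemize}
\item If $\xi'$ is a unit, or if $n\ge1$ and $\rho'\in\fp$, only units $c$ occur. The value is $1$.
\item If $\xi'\in\fp$ and $\rho'$ is a unit, then $K$ is unramified by \eqref{rel}. Comparing $y'$ with a generator in \eqref{sign} shows that $\ord\xi'-n$ is even. The value is $\sum_{j=0}^{\ord\xi'-n}(-1)^j=1$.
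\item If $n=0$ and $\xi',\rho'\in\fp$, then $c$ or $\xi'/c$ must be a unit. The value is $1+\eta(\xi')=2$, since $B$ is split.
\end{itemize}
As $Y\setminus K$ is dense in $Y$, this determines $\CT\Phi'|_Y$. Below we use that an integral element $e\in B$ lies with $\tau$ in a common maximal order if and only if $\tr(\tau e)\in\CO$.

\s{\em The case $n=0$}. Here $Y_0=Y\cap R$, since optimal embeddings into $M_2(\CO)$ are conjugate.

Let $K$ be unramified. Then $Y_1=Y\cap R=Y_0$. If $y'\in Y_0$ has $\xi'\in\fp$, then $y'\in\CO_K+\varpi R$ and $y'\notin\CO+\varpi R$. So $\Delta$ is a unit, and hence so is $\rho'$. The third situation does not occur, and $\CT\Phi'|_Y=1_{Y_0}$.

Let $K$ be ramified, and put $R'=\varpi_KR\varpi_K^{-1}$. Then $Y_1=Y\cap(R\cup R')$. The $\CO_K$-module $R\cap R'$ has index $q$ in $R$, so it equals $\CO_K+\varpi_KR$. Thus $y'\in Y_1$ lies in $R\cap R'$ exactly when $\xi'\in\fp$, and then $\rho'\in\fp$ as well. It follows that $\CT\Phi'|_Y=1_{Y\cap R}+1_{Y\cap R'}$. The $R^\times$-average of $\pi(\varpi_K^{\pm1})f$ is $\frac{a_v}{q+1}f$. Therefore $1_{Y\cap R'}\equiv\frac{a_v}{q+1}1_{Y_0}$.

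\s{\em The case $n\ge1$, with $y$ not exceptional}. Now $\CT\Phi'|_Y=1_{Y_1}$, and $Y_1=Y_0\cup\varpi_KY_0\varpi_K^{-1}$ by Lemma \ref{orbit}. If $K$ is unramified, this is $Y_0$.

Let $K$ be ramified. Since $f$ is fixed by $K^\times$, it suffices to show that the two classes coincide exactly when $\delta_Q=1$. They coincide if and only if $F[y]$ meets $\varpi_KR^\times$. An element of this intersection has an Eisenstein characteristic polynomial. Its existence therefore forces $\CO[y]$ to be maximal and $y\in\CO+\varpi_KR$. Conversely, suppose that $\CO[y]$ is maximal and $y\in\CO+\varpi_Ke$ with $e\in R$. Then $e$ is a unit, since otherwise $\varpi_Ke/\varpi$ would be integral.

So the classes coincide exactly when $\CO[y]$ is maximal and $\ord\xi>n$. For $n=1$ maximality is automatic, because either $R$ is the maximal order of a division algebra or $y$ is assumed not exceptional. This is the condition $\delta_Q=1$.

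\s{\em The exceptional case}. Again $\CT\Phi'|_Y=1_{Y_1}$. Let $R_1,R_2$ be the maximal orders containing $\CO_K$, so that $R=R_1\cap R_2$ has radical $\varpi_KR$. After translating $y$ by $\CO$, we may assume that $y/\varpi$ is integral. Then $y\in\varpi_KR$, so $\delta_Q=1$ and $\tr(\tau y)\in\fp$. Hence
\[
Y_1=\{y'\in Y:\tr(\tau y'/\varpi)\in\CO\}=Y\cap(\varpi R_1\cup\varpi R_2).
\]
Say $y/\varpi\in R_1\setminus R_2$, and identify $R_1=M_2(\CO)$ and $R=\smat\CO\CO\fp\CO$. The elements of $R_1\setminus R_2$ are those whose lower left entry is a unit. Each is conjugate to its companion matrix under the upper triangular subgroup of $\GL_2(\CO)$. Thus $Y_1$ is the disjoint union of $Y_0$ and $Y\cap\varpi R_2$. The second set is stable under $R_2^\times$, and $\pi^{R_2^\times}=0$. So $1_{Y_1}\equiv1_{Y_0}$, as required.
\end{proof}

\subsection{Archimedean Computations}\label{sarch}

Let $F=\BR$ and $K=\BC$. By \cite[Lemma 3.1]{CST}, $B$ is a division algebra exactly when $\sigma$ is a discrete series. Let $x$ and $\fq$ be normalized as in \S\ref{speriod}, with stabilizers $T$ and $T'$. Let $\ell$ and $\ell'$ be continuous invariant linear forms for these tori, on the smooth vectors of $\pi$ and $\sigma\otimes\eta$. The function $\Phi'$ used below for discrete series is that of Shintani \cite{Sh}.

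\begin{lem}\label{arch}
There are $\Phi\in\CS(B_0)$ and $\Phi'\in\CS(\CQ)$, independent of $m$ and of the same weight under $\Mp_2(\BR)$, with the following property. Put $\lambda=\varrho|m|^{1/2}$. For an exponent $\kappa$ depending only on $\sigma$ and the sign of $m$, the integrals
\[
\int_{T\backslash G}\Phi(\varrho\,h^{-1}xh)\,\ell(hf)\,dh,\qquad
\int_{T'\backslash\PGL_2(\BR)}\Phi'(\varrho\,\fq\circ h)\,\ell'(h\varphi)\,dh,
\]
divided by $\frac12\lambda^\kappa e^{-2\pi\lambda^2}$, tend to $\ell(f^*)$ and $\ell'(\varphi^*)$ as $\varrho\to\infty$. For the discrete series of weight $2k$ we have $\kappa=k-1$.
\end{lem}

\begin{proof}
Write a trace zero matrix as $\mathbf x=u_0J+u_1H+u_2H'$, where $H'=\smat0110$. Put $\mathcal G=e^{-2\pi(u_0^2+u_1^2+u_2^2)}$. Identify these matrices with $\CQ$ by $\mathbf x\mapsto\frac12\sqrt{m_1}\det(\mathbf x\mathbf u,\mathbf u)$. The quadratic form of $\CQ$ becomes $u_1^2+u_2^2-u_0^2$. The form $\varrho\fq$ becomes $\lambda H$ if $m>0$, and $\lambda J$ if $m<0$. On $\PGL_2(\BR)$ use the measure $d^\times t\,du\,d\mathsf k$ in the coordinates $a(t)n(u)\mathsf k$, where $\mathsf k\in\mathrm{PSO}_2$ and this group has volume one. Note that
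\[
n(u)^{-1}Hn(u)=H+uJ+uH' .
\]

Let $\sigma$ be the discrete series of weight $2k$. Take $\Phi'=(u_1-iu_2)^k\mathcal G$, which has weight $k+\frac12$. The second integrand is right invariant under $\mathrm{SO}_2$. The form $\ell'$ is a multiple of the Hecke integral, and the Kirillov function of $\varphi$ is a multiple of $t^ke^{-2\pi t}1_{t>0}$. So $\ell'(n(u)\varphi)=(1-iu)^{-k}\ell'(\varphi)$, and the second integral is
\[
\ell'(\varphi)\int_\BR\lambda^ke^{-2\pi\lambda^2(1+2u^2)}du=\tfrac12\lambda^{k-1}e^{-2\pi\lambda^2}\ell'(\varphi).
\]
Let $\mathcal P$ be the $K^\times$-invariant harmonic polynomial of degree $k-1$ on $B_0$ with $\mathcal P(x_1)>0$. The function $\mathcal Pe^{-2\pi\RN}$ also has weight $k+\frac12$. We have $\ell(hf)=\ell(f)\mathcal P(h^{-1}xh)/\mathcal P(x)$. So for this function the first integral is a fixed positive constant times $\lambda^{k-1}e^{-2\pi\lambda^2}\ell(f)$. Take for $\Phi$ the appropriate multiple.

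Now let $\sigma$ be a principal or complementary series. Put $\varepsilon=1$ if it is odd and $\varepsilon=0$ if it is even. Then $\sigma\otimes\eta$ has parity $1-\varepsilon$. Take $\Phi=u_0^\varepsilon\mathcal G$ and $\Phi'=u_0^{1-\varepsilon}\mathcal G$. The two quadratic forms are negatives of each other, so both functions have weight $\varepsilon-\frac12$. Both integrands are right invariant under $\mathrm O_2$.

If $\varrho x=\lambda J$, use polar coordinates on $\CH$, with $w$ the hyperbolic cosine of the distance from $i$. On the identity component $\ell(hf)=p(w)\ell(f)$, where $p$ is bounded and continuous and $p(1)=1$. The first integral is
\[
4\pi\,\ell(f)\int_1^\infty(\lambda w)^\varepsilon e^{-2\pi\lambda^2(2w^2-1)}p(w)\,dw=\tfrac12\lambda^{\varepsilon-2}e^{-2\pi\lambda^2}\big(\ell(f)+o(1)\big).
\]
If $\varrho x=\lambda H$, the function $\ell(n(u)f)$ is smooth, of moderate growth, and of parity $\varepsilon$. Its derivative at $0$ is $8\pi\ell(\partial f)$. The first integral is
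\[
\int_\BR(\lambda u)^\varepsilon e^{-2\pi\lambda^2(1+2u^2)}\ell(n(u)f)\,du=\tfrac12\lambda^{-1-\varepsilon}e^{-2\pi\lambda^2}\big(\ell(\partial^\varepsilon f)+o(1)\big).
\]
The second integral is given by the same two formulae, with $J$ and $H$ exchanged and $\varepsilon$ replaced by $1-\varepsilon$. This leaves the exponent of $\lambda$ unchanged.
\end{proof}

\end{document}
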